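\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{tm}{Theorem}[section]
\newtheorem{lemma}[tm]{Lemma}
\newtheorem{prop}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{exmps}{Examples}
\newtheorem*{rem}{Remark}
\newtheorem*{rems}{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ran}{ran}

\title{Orthonormal wave packet bases and tilings of the time-frequency plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

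\begin{document}

\begin{abstract}
Gabor-type bases, wavelets, and the $\alpha$-Gabor-wavelet systems between them are usually pictured as tilings of the time-frequency plane by boxes of constant area. We determine when this picture is correct. A family of boxes carries an orthonormal basis of $L^2(\R)$ made of real wave packets, one on each box and with uniform Schwartz localization, if and only if it is a bounded perturbation of a tiling in which neighbouring boxes have comparable shapes. The shapes may depend on time and frequency together and may range over infinitely many scales. No group, lattice or product structure is assumed. As a consequence, every family of disjoint rectangles of a fixed area above the critical one carries an orthonormal system of such packets.
\end{abstract}

\maketitle

\section{Introduction}

Gabor analysis and wavelet theory both expand a function into translated, modulated and dilated windows. Each atom occupies a \emph{Heisenberg box} in the time-frequency plane, and the two theories differ in how the boxes are arranged. In search of a framework containing both, Feichtinger and Fornasier \cite{FF} let the length of the boxes at frequency $\xi$ be $(1+|\xi|)^{-\alpha}$. Fornasier \cite{Fo} then showed, using the localization of frames \cite{Gr}, that for $0\le\alpha<1$ and sufficiently dense sampling these systems are Banach frames for the $\alpha$-modulation spaces. Frames are now available for very general coverings of the frequency domain, see for instance \cite{BN2,Gre}. D\"orfler and Romero \cite{DR} adapted frames to irregular covers of the phase space itself, by sets of bounded diameter in either the Gabor or the wavelet geometry.

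Behind these constructions lies a more basic question. \emph{Which arrangements of boxes correspond to an orthonormal basis of well localized atoms?} The heuristic answer, familiar in signal processing and in microlocal analysis \cite{Fe}, is that the boxes should tile the plane. In the Walsh model every dyadic tiling does give a basis \cite{TV}. For the Fourier transform the situation is more delicate. Because of the Balian--Low theorem one has to allow atoms with two frequency peaks $\pm\xi$, and the classical wavelet packets are not uniformly localized \cite{CMW}. Uniform localization is achieved by the wavelets of Lemari\'e and Meyer \cite{LM}, by Wilson bases \cite{DJJ}, and by the local cosines of Coifman and Meyer \cite{CM} on slowly varying partitions of the time axis. Laeng \cite{La} and Villemoes \cite{Vi} treated partitions of the frequency axis. Villemoes' theorem, for dyadic partitions with a local variation condition, is the closest predecessor of ours, and it underlies the wave atoms of \cite{DY}. All these tilings arise by first slicing one of the two axes. More general tilings have been realized for discrete signals \cite{HKRV,BK}, but as far as we know without localization estimates that are uniform in the number of scales. We know of no theorem in the opposite direction, which would derive a tiling from a basis whose atoms have arbitrary shapes.

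In this paper we answer the question. Call a tiling of the half-plane $\xi\ge0$ by boxes of area $1/2$ \emph{regular} if neighbouring boxes have comparable lengths. We prove in Theorem \ref{existence} and Theorem \ref{main} that
\begin{quote}
\emph{every regular tiling carries an orthonormal basis of real wave packets with uniform Schwartz localization, and the boxes of every such basis can be moved by a bounded distance so that they form a regular tiling.}
\end{quote}
Thus the Gabor geometry, the wavelet geometry and all the $\alpha$-geometries are instances of one construction. Up to bounded perturbations, that construction exhausts the possible geometries.

The main obstacle is that matrices which are localized across infinitely many scales need not have localized inverses, as is well known for wavelets. One therefore cannot simply orthonormalize an approximate basis. We work instead with the projections $P_j$ onto the span of the atoms of length less than $2^j$. Each of them is localized at the \emph{single} scale $2^j$, where inversion is harmless. To build a basis we construct projections that are nested up to super-exponentially small errors, and we make them exactly nested by a bisection of the set of scales. To recover a tiling we show that the range of $P_j$ and the kernel of $P_k$, $k\gg j$, occupy regions that cannot cross, and then we count dimensions.

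Section 2 contains the definitions and three lemmas on localized operators. The bases are constructed in Section 3. In Section 4 we prove the converse, state the characterization, and comment on its scope.

\subsection{Notations}
We write $T_xf(t)=f(t-x)$, $M_\xi f(t)=e^{2\pi i\xi t}f(t)$, $D_sf(t)=s^{-1/2}f(t/s)$, $\hat f(\xi)=\int f(t)e^{-2\pi i t\xi}dt$, and
\[
\Op(a)f(x)=\int a(x,\xi)\hat f(\xi)e^{2\pi ix\xi}d\xi .
\]
The symbol $\|\cdot\|$ is the $L^2$-norm or the operator norm. Projections are orthogonal. An operator is \emph{real} if it preserves real-valued functions. The constants in $\lesssim$ and $O(\cdot)$ never depend on boxes or scales, and an estimate with $\lesssim_N$ holds for every $N$. We set $\Omega=\R\times[0,\infty)$ and write $z=(x,\xi)$, $z'=(x',\xi')$ for its points.

\section{Wave packets and localized operators}

\subsection{Heisenberg boxes and regular tilings}
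A \emph{box} is a half-open rectangle $R=I\times J\subset\Omega$ of area $1/2$, so that $R$ and its mirror image have total area $1$. Its centre is $z_R=(x_R,\xi_R)$, its \emph{length} is $s_R=|I|$, and $CR$ is its concentric dilate. We use the metric
\[
d(R,R')=\log\inf\{C\ge1:\ R\subset CR',\ R'\subset CR\}.
\]
Two families of boxes are \emph{equivalent} if some bijection between their index sets moves the boxes by a bounded distance.

\begin{definition}
A family of functions $\{f_\lambda\}$ is \emph{adapted} to the boxes $\{R_\lambda\}$ if
\begin{equation}\label{packet}
f_\lambda=\re\big(M_{\xi_{R_\lambda}}T_{x_{R_\lambda}}D_{s_{R_\lambda}}g_\lambda\big),
\end{equation}
where the complex \emph{windows} $g_\lambda$ form a bounded subset of the Schwartz space $\cS(\R)$. We then call $f_\lambda$ a \emph{wave packet} on $R_\lambda$.
\end{definition}

The term wave packet always includes this uniformity. Windows are not unique. A family adapted to $\{R_\lambda\}$ is adapted to every equivalent family.

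\begin{definition}
A family of pairwise disjoint boxes is a \emph{regular packing} if there are $\kappa>1$ and $C\ge1$ such that any two of its members satisfy
\begin{equation}\label{regular}
\kappa R\cap\kappa R'\ne\emptyset\quad\Longrightarrow\quad s_R\le Cs_{R'} .
\end{equation}
It is a \emph{regular tiling} if it also covers $\Omega$ up to a null set.
\end{definition}

\begin{exmps}
Cut $[0,\infty)$ into intervals $J$, and cut each strip $\R\times J$ into boxes. If $|J|\asymp(1+\xi)^\alpha$ for $\xi\in J$, where $0\le\alpha\le1$, we get the regular tilings underlying \cite{FF,Fo}. The intervals $[2^j,2^{j+1})$, $j\in\Z$, give the regular tiling of homogeneous wavelets. Tilings without a strip structure appear in Corollary \ref{cor}.
\end{exmps}

\subsection{Localization at a fixed scale}
Let $\cD_j$ consist of the \emph{dyadic boxes of level} $j$,
\[
B=2^j[k,k+1)\times2^{-j-1}[m,m+1),\qquad (k,m)\in\Z\times\N_0,
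\]
and let $\cD=\bigcup_j\cD_j$. For $B,B'\in\cD_j$ we denote by $|B-B'|$ the distance of their labels $(k,m)$. A \emph{cell of level} $j$ is a rectangle $2^j[k,k+1)\times2^{-j}[m,m+1)$. It is a union of two boxes of $\cD_j$, and also of two boxes of $\cD_{j-1}$.

Let $\theta:\R\to[0,\pi/2]$ be smooth, with $\theta(x)+\theta(-x)=\pi/2$ and $\theta=0$ on $(-\infty,-1/2]$. For $\ell=1,2$ the local cosines
\[
w^{\ell,\theta}_{k,m}(x)=\sqrt{2/\ell}\,\sin\theta(x-k\ell)\,\cos\theta(x-k\ell-\ell)\,\cos\frac{\pi(m+\frac12)(x-k\ell)}{\ell}
\]
form an orthonormal basis of $L^2(\R)$. For each $k$, the systems $\{w^{2,\theta}_{k,m}\}_m$ and $\{w^{1,\theta}_{2k,m},w^{1,\theta}_{2k+1,m}\}_m$ have the same closed span \cite{CM,AWW}. We fix a $\theta$ that vanishes on $(-\infty,-1/4]$, and put $w_B=D_{2^j}w^{1,\theta}_{k,m}$ for $B\in\cD_j$. Then $\{w_B\}_{B\in\cD_j}$ is an orthonormal basis adapted to $\cD_j$.

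For an operator $X$ we write $X=O_j(\eps)$ if
\begin{equation}\label{decay}
|\langle Xw_B,w_{B'}\rangle|\lesssim_N\eps\,(1+|B-B'|)^{-N},\qquad B,B'\in\cD_j .
\end{equation}
For $\tau\in\R^2$ let $X^\tau$ be the conjugate of $X$ by the unitary operator $w_B\mapsto e^{i\tau\cdot(k,m)}w_B$, and set $\|X\|_{j,N}=\max_{|\gamma|\le N}\|\partial^\gamma_\tau X^\tau\|$. This norm controls the constant of order $N$ in \eqref{decay}. By Schur's test it is controlled by the constant of order $N+3$. In particular
\begin{equation}\label{interp}
\|X\|_{j,N}\lesssim_N\|X\|^{1/2}\,\|X\|_{j,2N+6}^{1/2}.
\end{equation}
The next lemma collects standard facts, compare \cite{Ja,Gr}.

\begin{lemma}\label{basic}
\begin{itemize}
\item[(a)] A real function $f$ is a wave packet on $B\in\cD_j$ if and only if $|\langle f,w_{B'}\rangle|\lesssim_N(1+|B-B'|)^{-N}$ for $B'\in\cD_j$. Its window can be chosen with $\|g\|\le C\|f\|$, where $C$ is absolute.
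\item[(b)] The property $X=O_j(1)$ is preserved by products and adjoints. It is preserved by the holomorphic functional calculus along a fixed contour on which the resolvents are uniformly bounded.
\item[(c)] If $X=O_j(1)$, then $\|X\|_{k,N}\le C_N^{1+|j-k|}$ for all $k$ and $N$.
\item[(d)] Let $X=O_j(1)$. If $\chi$ is bounded and Lipschitz, and $\chi_1,\chi_2$ are bounded by $1$ with supports at distance $r$, then the multiplication operators satisfy
\[
\|[X,\chi]\|\lesssim2^j\|\chi'\|_\infty,\qquad\|\chi_1X\chi_2\|\lesssim_N(1+2^{-j}r)^{-N}.
\]
The same holds for even Fourier multipliers, with $j$ replaced by $-j$ on the right.
\end{itemize}
\end{lemma}

\begin{proof}
By dilation let $j=0$.

(a) The inner product of packets on $B$ and $B'$ is bounded by the values of two short-time Fourier transforms of Schwartz functions at $(x_B-x_{B'},\xi_B\mp\xi_{B'})$. Since $\xi_B+\xi_{B'}\ge|\xi_B-\xi_{B'}|$, it decays rapidly. Conversely, let $\tilde w_{B'}$ be $w_{B'}$ with the last cosine replaced by the complex exponential. These functions form a Bessel sequence, and the Schwartz seminorms of $(M_{\xi_B}T_{x_B})^{-1}\tilde w_{B'}$ grow polynomially in $|B-B'|$. So $g=(M_{\xi_B}T_{x_B})^{-1}\sum\langle f,w_{B'}\rangle\tilde w_{B'}$ is a window as required.

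(b) Differentiate products and resolvents with respect to $\tau$.

(c) By (a), passing to an adjacent level multiplies the constant of order $N\ge3$ in \eqref{decay} by a factor that depends only on $N$.

(d) Let $F_m$ be the Fourier projection onto $\{m\le2|\xi|<m+1\}$, and let $G_m$ be the projection onto the span of $\{w^{1,\theta}_{k,m}\}_k$. The Fourier transform of an element of this span is $\hat w^{1,\theta}_{0,m}$ times a $1$-periodic function. Hence $\|F_mG_{m'}\|$ decays rapidly in $m-m'$. So does $\|G_mXG_{m'}\|$, and therefore so does $\|F_mXF_{m'}\|$. In the same way $\|1_{[k,k+1)}X1_{[k',k'+1)}\|$ decays rapidly in $k-k'$. All the estimates now follow from Schur's test for block matrices.
\end{proof}

By (a) and (c), a real operator $X=O_j(1)$ preserves the wave packets on boxes of length $\asymp2^j$. Since bounded sets of $\cS$ are relatively compact, (a) also shows that \emph{wave packets which tend to $0$ in $L^2$ have windows which tend to $0$ in $\cS$.}

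\subsection{Passing between scales}
Define a bijection $\beta:\cD_j\to\cD_{j+1}$ on labels by $\beta(2k+r,m)=(k,2m+r)$, $r=0,1$. The boxes $B$ and $\beta B$ lie in the same cell of level $j+1$. We first deform the basis of one level into that of the next. The factorization used for this is modelled on the index theory of one-dimensional quantum walks \cite{GNVW}.

\begin{lemma}\label{path}
For each $j$ there are real unitary operators $W(t)$, $0\le t\le1$, with $W(0)=1$, $W(1)w_B=\pm w_{\beta B}$ for $B\in\cD_j$, and $W(t)-W(t')=O_j(|t-t'|)$.
\end{lemma}

\begin{proof}
Let $j=0$. For fixed $k$, give $w^{1,\theta}_{2k+r,m}$ the number $2m+r$. The map $w^{1,\theta}_{2k+r,m}\mapsto w^{2,\theta}_{k,2m+r}$ is then a real orthogonal matrix $G$ on $\ell^2(\N_0)$. It is independent of $k$ and has rapid off-diagonal decay. Given a small $\eps$, choose $L$ such that deleting the entries at distance $\ge L$ from the diagonal gives a matrix $G_0$ with $\|G-G_0\|\le\eps$.

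Let $E_n$ be the projection onto the first $n$ coordinates, for $n=L,3L,5L,\dots$. The commutator $[G_0,E_n]$ is supported in the block $J_n=[n-L,n+L)$. So the symmetric matrix $GE_nG^*-E_n=[G,E_n]G^*$ is within $O(\eps)$ of its compression to $J_n$. Hence there is a real projection $F_n$ within $O(\eps)$ of $GE_nG^*$ that differs from $E_n$ only in the block $J_n$. Its rank is $n$. Therefore one orthogonal matrix $H$, block diagonal with blocks $J_n$, satisfies $HF_nH^*=E_n$ for all these $n$. It follows that $\|[HG,E_n]\|=O(\eps)$.

Now cut $\N_0$ at $L,3L,\dots$. For this partition each off-diagonal block of $HG$ has norm $O(\eps)$, and $HG_0$ has at most five non-zero block diagonals. Thus $HG$ is within $O(\eps)$ of a block diagonal matrix, and hence of a block diagonal orthogonal matrix $H'$. So $G=H^*H'e^X$, where $X=\log(H'^*HG)$ is real, skew-symmetric and rapidly decaying. Every finite orthogonal matrix is the exponential of a skew-symmetric matrix of norm at most $\pi$, times a diagonal matrix of signs. Moving the signs to the right we obtain $G=e^{X_1}e^{X_2}e^{X_3}\Sigma$, with $X_1,X_2,X_3$ of the same type as $X$ and with $\Sigma$ a diagonal matrix of signs.

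The path $e^{tX_1}e^{tX_2}e^{tX_3}$, used for all $k$ at once, carries $w^{1,\theta}_{2k+r,m}$ to $\pm w^{2,\theta}_{k,2m+r}$. We continue with the bases $w^{2,\theta_t}$, where $\theta_t=(1-t)\theta+t\theta(\cdot/2)$, and arrive at the basis of level $1$. The $t$-derivatives of these functions are wave packets. So both parts of the path satisfy the Lipschitz estimate, by Lemma \ref{basic}.
\end{proof}

The next lemma takes the place of a Wiener lemma across scales.

\begin{lemma}\label{nest}
Let $\tilde P_j=O_j(1)$, $j\in\Z$, be real projections such that
\[
\|\tilde P_j(1-\tilde P_{j+n})\|\lesssim_N\eps\,2^{-Nn},\qquad n\ge1 .
\]
If $\eps$ is small enough, there are real projections $P_j=O_j(1)$ with $P_j\le P_{j+1}$ and $\|P_j-\tilde P_j\|\lesssim\eps$.
\end{lemma}

\begin{proof}
Let $\Phi(X,Y,Z)$ be the Riesz idempotent of $X+(Z-X)Y(Z-X)$ for the circle $|\zeta-1|=1/2$. On a norm neighbourhood of fixed radius of the set of increasing triples of projections, $\Phi$ is holomorphic, has bounded derivatives of every order, and has an absolute Lipschitz constant $L\ge2$ for the maximum norm. If $X,Y,Z$ are real projections, so is $\Phi(X,Y,Z)$. It lies between $X$ and $Z$ if $X\le Z$, and it equals $Y$ if $X\le Y\le Z$.

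If projections satisfy $\|X(1-Y)\|,\|Y(1-Z)\|\le\eta$ with $\eta$ small, there are projections $X'\le Y\le Z'$ within $C\eta$ of $X$ and $Z$. Indeed, take for $X'$ and $1-Z'$ the spectral projections near $1$ of $YXY$ and $(1-Y)(1-Z)(1-Y)$.

Put $\eps_r=\sup_j\|\tilde P_j(1-\tilde P_{j+2^r})\|\lesssim_N\eps2^{-N2^r}$. Given $m\ge0$, let $P^m_j=\tilde P_j$ for $j\in2^m\Z$. Then define successively, for $r=m-1,\dots,0$ and $j$ an odd multiple of $2^r$,
\[
P^m_j=\Phi\big(P^m_{j-2^r},\tilde P_j,P^m_{j+2^r}\big).
\]
Downward induction on $r$ gives $\|P_j^m-\tilde P_j\|\le C\sum_{s\ge r}L^{s-r+1}\eps_s\lesssim\eps$, so the recursion stays in the domain of $\Phi$. The families $P^{m+1}$ and $P^m$ differ by $O(\eps_m)$ on $2^m\Z$. Therefore
\begin{equation}\label{small}
\|P_j^{m+1}-P_j^m\|\lesssim L^m\eps_m\qquad\text{for all }j .
\end{equation}

Fix $j$ and $N$, and form the conjugates $X^\tau$ at level $j$. The operator $P_j^m$ arises from the $\tilde P_k$ with $|k-j|\le2^m$ by at most $m$ nested applications of $\Phi$, and $\Phi$ commutes with conjugation. Suppose that the three arguments satisfy $\|\partial_\tau^\gamma X^\tau\|\le A^{|\gamma|}$ for $1\le|\gamma|\le N$. By the chain rule the value satisfies the same bounds with $C_NA$ in place of $A$. With Lemma \ref{basic}(c) this gives $\|P_j^m\|_{j,N}\le C_N^{2^m}$, for a new constant $C_N$. By \eqref{interp} and \eqref{small},
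\[
\sum_m\|P_j^{m+1}-P_j^m\|_{j,N}\lesssim_N\sum_m\big(L^m\eps_mC_{2N+6}^{2^{m+1}}\big)^{1/2}\lesssim_N1 .
\]
Hence $P_j=\lim_mP_j^m$ exists and is $O_j(1)$.

Finally, choose $a\in2^m\Z$ with $a\le j<a+2^m$. Replace $\tilde P_a$ by a subprojection of $\tilde P_{a+2^m}$ at distance $O(\eps_m)$, and run the recursion on $[a,a+2^m]$. The result is an increasing family within $O(L^m\eps_m)$ of $P^m$. Letting $m\to\infty$ gives $P_j\le P_{j+1}$.
\end{proof}

\section{Orthonormal bases for regular tilings}

\subsection{Filtrations of the half-plane}
We describe a tiling by the regions that its short boxes fill.

\begin{definition}
Let $K\ge1$. A \emph{$K$-filtration} is a sequence of sets $U_j\subset\Omega$, $j\in\Z$, such that $U_j$ is a union of cells of level $j$ and
\[
\Omega\cap\big(U_j+[-K2^j,K2^j]\times[-K2^{-j},K2^{-j}]\big)\subset U_{j+1}.
\]
Its set of \emph{tiles} is $\cT=\bigcup_j\{B\in\cD_j:\ B\subset U_{j+1}\setminus U_j\}$.
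\end{definition}

The tiles of level $j$ partition $U_{j+1}\setminus U_j$. For such a tile, $2B\cap\Omega\subset U_{j+2}\setminus U_{j-1}$. Hence $\cT$ is a regular packing. It is a tiling exactly when $\bigcap U_j$ and $\Omega\setminus\bigcup U_j$ are null sets.

For elements of $\Omega\times\Z$ and $c>0$, we say that $(z,j)$ \emph{$c$-crosses} $(z',k)$ if
\[
2^{j-k}\le c,\qquad|x-x'|\le c2^k,\qquad|\xi-\xi'|\le c2^{-j}.
\]
This means that a short box centred at $z$ and a much longer one centred at $z'$ form a cross.

\begin{lemma}\label{separate}
Let $\cM^-,\cM^+\subset\Omega\times\Z$, and assume that no element of $\cM^-$ $c$-crosses an element of $\cM^+$. For every $K$ there are $n=n(c,K)$ and a $K$-filtration such that $z\in U_{j+n}$ for $(z,j)\in\cM^-$, and $z'\notin U_{k-n}$ for $(z',k)\in\cM^+$.
\end{lemma}

\begin{proof}
Choose $n\ge0$ with $2(K+1)2^{-n}\le c$, and take the smallest $K$-filtration with the first property. A point $z'\in U_{k-n}$ is reached from some $(z,j)\in\cM^-$ with $j+n\le k-n$ by one displacement for each $l=j+n,\dots,k-n$. This displacement is at most $(K+1)2^l$ in time and $(K+1)2^{-l}$ in frequency. Summing the two geometric series shows that $(z,j)$ $c$-crosses $(z',k)$. So $(z',k)\notin\cM^+$.
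\end{proof}

Since $K$ is arbitrary, the lemma provides a small parameter $1/K$ without any oversampling.

\subsection{Construction of the bases}
Given a filtration, let $\Pi_j$ be the projection onto the span of $\{w_B:\ B\in\cD_j,\ B\subset U_j\}$.

\begin{prop}\label{construct}
There is an absolute constant $K$ with the following property. For every $K$-filtration there is an orthonormal system $\{\psi_B\}_{B\in\cT}$ adapted to $\cT$, with windows in a fixed bounded subset of $\cS$. If $\cT$ is a tiling, this system is a basis, and the projection onto the span of its elements of level less than $j$ is within $1/4$ of $\Pi_j$.
\end{prop}

\begin{proof}
All constants below are independent of $K$, which is taken large.

\emph{Step 1. (Smooth cut-offs)} Reflect $U_j$ in the axis $\xi=0$, enlarge it, and mollify its characteristic function. This gives symbols $0\le a_j\le1$, even in $\xi$, with $a_j=1$ near the closure of $U_j$, $a_j=0$ on $\Omega\setminus U_{j+1}$, and
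\[
|\partial_x^p\partial_\xi^qa_j|\le C_{p,q}(K2^j)^{-p}(K2^{-j})^{-q}.
\]
The operators $A_j=\Op(a_j)$ are real. For $j=0$ we have $A_0M_\xi T_x=M_\xi T_x\Op(a_0(z+\cdot))$. The symbol $K(a_0(z+\cdot)-a_0(z))$ grows at most linearly and has bounded derivatives, uniformly in $z$ and $K$. Hence, by dilation, $K(A_j-a_j(z_B))w_B$ is a wave packet on $B$ whenever $B\in\cD_j\cup\cD_{j+1}$. It follows that $A_{j-1},A_j=O_j(1)$ and
\begin{equation}\label{cut}
A_{j-1}(1-\Pi_j)=O_j(1/K),\qquad\Pi_j(1-A_j)=O_j(1/K).
\end{equation}
We also claim that
\begin{equation}\label{onesided}
\|A_j(1-A_k)\|\lesssim_Nh^N,\qquad h=K^{-2}2^{j-k},\quad k>j .
\end{equation}
The order of the factors matters here. By dilation let $j=0$. The symbol of the product is the oscillatory integral
\[
h^{-1}\iint a_0(x,\xi+K\eta)\,(1-a_k)(x+K2^ky,\xi)\,e^{-2\pi iy\eta/h}\,dy\,d\eta .
\]
The amplitude has uniformly bounded derivatives in $(y,\eta)$. It vanishes to infinite order at the origin, because $a_0$ and $1-a_k$ have disjoint supports. By stationary phase the integral is $O(h^N)$ for every $N$. The same holds for its derivatives in $(x,\xi)$, since each of them costs at most a factor $1/h$. The Calder\'on--Vaillancourt theorem gives \eqref{onesided}. See \cite[Chapter 4]{Zw} for both tools.

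\emph{Step 2. (Nested projections)} Set
\[
X_j=A_{j-1}+(1-A_{j-1})\Pi_jA_j,\qquad\text{so that}\qquad1-X_j=(1-A_{j-1})(1-\Pi_jA_j).
\]
By \eqref{cut}, $X_j=\Pi_j+O_j(1/K)$. By \eqref{onesided},
\begin{equation}\label{XX}
\|X_j(1-X_k)\|\lesssim_NK^{-1}2^{-N(k-j)},\qquad k\ge j+2 .
\end{equation}
Let $E_j=\Pi_j+O_j(1/K)$ be the Riesz idempotent of $X_j$ for the spectrum near $1$. Then $E_j=f(X_j)X_j$ and $1-E_j=(1-X_j)g(X_j)$, with fixed functions $f,g$ that are holomorphic near $\{0,1\}$. So \eqref{XX} holds for the $E_j$ as well.

The projection with the same kernel as $E_j$ is given by the Kerzman--Stein formula \cite{KS},
\[
\tilde P_j=(1+E_j-E_j^*)^{-1}E_j=\Pi_j+O_j(1/K).
\]
Since $\tilde P_j(1-\tilde P_k)=\tilde P_jE_j(1-E_k)(1-\tilde P_k)$, the $\tilde P_j$ also satisfy \eqref{XX}. For them it remains true when $k=j+1$, because \eqref{cut} gives $\|\Pi_j(1-\Pi_{j+1})\|\lesssim1/K$. Lemma \ref{nest} now yields increasing real projections $P_j=O_j(1)$ with $\|P_j-\Pi_j\|\lesssim1/K$.

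\emph{Step 3. (A basis for each layer)} Fix $j$, let $Q=P_{j+1}-P_j$, and let $\Gamma$ be the projection onto the span of $\{w_B:B\in\cT\cap\cD_j\}$. With the path of Lemma \ref{path} define $V=O_j(1)$ by
\[
Vw_B=W(t_B)w_B,\qquad t_B=1-a_j(z_B),\quad B\in\cD_j .
\]
The $(B',B'')$ entries of $V^*V$ and $VV^*$ become those of the identity if every $t_B$ occurring in them is replaced by $t_{B'}$. Since $|t_B-t_{B'}|\lesssim|B-B'|/K$, both products are $1+O_j(1/K)$.

The operator $V$ fixes $w_B$ if $B\subset U_j$, and it maps $w_B$ to $\pm w_{\beta B}$ if $B\not\subset U_{j+1}$. As $U_{j+1}$ is a union of cells of level $j+1$, we obtain
\[
V\Gamma V^*=VV^*-\Pi_j-(1-\Pi_{j+1}).
\]
The right side is within $O(1/K)$ of $Q$, so $\|V\Gamma-QV\|\lesssim1/K$. Thus
\[
Y=QV\Gamma+(1-Q)V(1-\Gamma)
\]
is within $O(1/K)$ of $V$, and in particular invertible. It satisfies $Y=O_j(1)$ and $Y\Gamma=QY$. Its polar part $Z=Y(Y^*Y)^{-1/2}$ is real and unitary, with $Z=O_j(1)$ and $Z\Gamma=QZ$. The functions $\psi_B=Zw_B$, $B\in\cT\cap\cD_j$, are therefore wave packets and form an orthonormal basis of $\ran Q$. Different layers are orthogonal.

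\emph{Step 4. (Completeness)} If $\cT$ is a tiling, then $a_j\to1$ almost everywhere as $j\to+\infty$, and $a_j\to0$ almost everywhere as $j\to-\infty$. By dominated convergence on Schwartz functions, $A_j$ has the weak limits $1$ and $0$. By \eqref{cut}, $\|A_{j-1}(1-P_j)\|\le1/2$ and $\|P_j(1-A_j)\|\le1/2$. If $P_jf=0$ for all $j$, then $|\langle A_{j-1}f,f\rangle|\le\|f\|^2/2$, so $f=0$. If $P_jf=f$ for all $j$, then $|\langle(1-A_j)f,f\rangle|\le\|f\|^2/2$, so again $f=0$. Hence the layers span $L^2(\R)$, and $P_j$ is the projection in the statement.
\end{proof}

From now on $K$ is the constant of this proposition. We shall use Hall's marriage theorem for locally finite bipartite graphs: if every finite set of vertices on one side has at least as many neighbours as elements, then that side can be matched injectively. If this holds for both sides, the Schr\"oder--Bernstein argument gives a perfect matching.

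\begin{tm}\label{existence}
Every regular packing carries an adapted orthonormal system, and every regular tiling carries an adapted orthonormal basis of $L^2(\R)$. The Schwartz seminorms of the windows are bounded in terms of the constants in \eqref{regular} only.
\end{tm}

\begin{proof}
Put $j_R=\lfloor\log_2s_R\rfloor$ and $\cM^-=\cM^+=\{(z,j_R):z\in R\}$, where $R$ runs through the packing. Let $c=\min\{(\kappa-1)/8,1/(2C)\}$. If $(z,j_R)$ $c$-crossed $(z',j_{R'})$, then $(x,\xi')\in\kappa R\cap\kappa R'$ and $s_{R'}>Cs_R$, contrary to \eqref{regular}. So Lemma \ref{separate} gives a $K$-filtration with $R\subset U_{j_R+n}\setminus U_{j_R-n}$ for every $R$.

Thus $R$ is covered by tiles, and the tiles meeting $R$ are at bounded distance from it. Since all boxes have the same area, any $p$ boxes of the packing meet at least $p$ tiles. Hall's theorem assigns to each $R$ its own tile $B(R)$ meeting it, and $\{\psi_{B(R)}\}$ is the required system. If the packing is a tiling, so is $\cT$. Then Hall's condition holds on both sides, and $R\mapsto B(R)$ can be chosen bijective.
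\end{proof}

\begin{cor}\label{cor}
\begin{itemize}
\item[(a)] Let $\kappa>1$. Every family of boxes whose dilates $\kappa R$ are pairwise disjoint carries an adapted orthonormal system, with bounds depending only on $\kappa$.
\item[(b)] Let $s:\Omega\to(0,\infty)$ be uniformly Lipschitz in $x$, and let $1/s$ be uniformly Lipschitz in $\xi$. Then there is an orthonormal basis adapted to a tiling with $s_R\asymp s(z)$ for $z\in R$.
\end{itemize}
\end{cor}

\begin{proof}
In (a), condition \eqref{regular} holds trivially. For (b), take $\cM^\pm=\{(z,\lfloor\log_2s(z)\rfloor):z\in\Omega\}$. A $c$-crossing with small $c$ would give $s(z')/2\le s(x,\xi')\le2s(z)$, which is incompatible with $s(z)\le2cs(z')$. Now apply Lemma \ref{separate} and Proposition \ref{construct}.
\end{proof}

Part (a) puts no restriction on the shapes. It is a Fourier counterpart of the orthogonality of Walsh packets on disjoint tiles. Part (b) applies to $s=(1+|x|)^{\alpha'}(1+\xi)^{-\alpha}$ with $\alpha,\alpha'\in[0,1]$. It also applies to $s=(2+\xi)^{-\alpha(x)}$, where the parameter $\alpha(x)\in[\alpha_0,1]$, $\alpha_0>0$, is any Lipschitz function of time.

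\section{The tiling of an orthonormal basis}

\subsection{The scale projections}
Let $\{\varphi_\lambda\}_{\lambda\in\Lambda}$ be an orthonormal basis adapted to arbitrary boxes $R_\lambda$. Passing to an equivalent family, we assume $R_\lambda\in\cD_{j_\lambda}$. By Lemma \ref{basic}(a), the packets on one box are uniformly close to a subspace of bounded dimension. So each box occurs a bounded number of times, and
\[
Q_j=\sum_{j_\lambda=j}\langle\cdot,\varphi_\lambda\rangle\varphi_\lambda=O_j(1).
\]
Put $P_j=\sum_{l<j}Q_l$. For $B\in\cD_j$ let $\Delta(B)=\inf_\lambda d(B,R_\lambda)$. Let $\sigma(B)=1$ if $\|P_jw_B\|^2\ge1/2$, and $\sigma(B)=0$ otherwise.

\begin{lemma}\label{labels}
\begin{itemize}
\item[(a)] $P_j=O_j(1)$.
\item[(b)] Fix $l\in\Z$. If $f$ is a wave packet on $B\in\cD_j$, then $\|(P_{j+l}-\sigma(B))f\|\to0$ uniformly as $\Delta(B)\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
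(a) Let $j=0$, and let $B,B'$ have labels $(k,m),(k',m')$. If $|k-k'|\ge3$, apply Lemma \ref{basic}(d) to each term of $P_0=\sum_{l<0}Q_l$. Summing gives $|\langle P_0w_B,w_{B'}\rangle|\lesssim_N|k-k'|^{-N}$. If $m\ne m'$, then up to errors $O(|m-m'|^{-N})$ in $L^2$ the spectra of $w_B$ and $w_{B'}$ lie in symmetric sets at distance $|m-m'|/4$. The same lemma, applied to $1-P_0=\sum_{l\ge0}Q_l$, gives the bound $O(|m-m'|^{-N})$.

(b) For each fixed $l$ we have $Q_{j+l}f\to0$ as $\Delta(B)\to\infty$, so we may take $l=0$. Consider the pair $(v,u)=(P_jw_B,(1-P_j)f)$ if $\sigma(B)=1$, and $(v,u)=(P_jf,(1-P_j)w_B)$ if $\sigma(B)=0$. If the claim fails, we obtain a sequence of boxes with $\Delta(B)\to\infty$ and packets $v\in\ran P_j$, $u\in\ker P_j$ on them, with norms bounded below. We dilate and translate so that $j=0$ and $x_B=0$.

Let $\chi\in C_c^\infty$ be real, and let $\Sigma_t=T_t+T_{-t}$, which is an even Fourier multiplier. For bounded $t$, the functions $\chi u$ and $\Sigma_tv$ are packets on $B$. For each $n\ge1$, Lemma \ref{basic}(d) gives
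\begin{align*}
\|P_0\chi u\|&\le\|[P_{-n},\chi]u\|+o(1)\lesssim2^{-n}+o(1),\\
\|(1-P_0)\Sigma_tv\|&\le\|[P_n,\Sigma_t]v\|+o(1)\lesssim2^{-n}+o(1).
\end{align*}
Hence $\langle\Sigma_tv,\chi u\rangle\to0$, uniformly for bounded $t$. Pass to a subsequence along which the windows of $u$ and $v$ converge in $\cS$ to $a\ne0$ and $b\ne0$, and $\xi_B$ converges in $[0,\infty]$.

If the limit of $\xi_B$ is finite, then $u$ and $v$ converge to non-zero Schwartz functions with $u(x)(v(x-t)+v(x+t))=0$ for all $x,t$. So $v$ is odd about every point of an interval. It is therefore periodic, which is impossible.

If $\xi_B\to\infty$, let $t\in\R$ and $|\zeta|=1$, and choose $t_B\to t$ with $e^{2\pi i\xi_Bt_B}=\zeta$. In the limit we get
\[
\re\big[\overline{a(x)}\big(\bar\zeta b(x-t)+\zeta b(x+t)\big)\big]=0 .
\]
As $\zeta$ is arbitrary, $|b(x-t)|=|b(x+t)|$ whenever $a(x)\ne0$. So $|b|$ is periodic, which is again impossible.
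\end{proof}

\subsection{Crossing wave packets}
Two real packets can cross and still be orthogonal, for instance by parity. We show that suitable \emph{pairs} of packets cannot.

A \emph{packet at} $(z,j)\in\Omega\times\Z$ is a function $f=\re(M_\xi T_xD_{2^j}g)$, with $g$ in a bounded subset of $\cS$. Put $f^\circ(y)=2^{j/2}f(x+2^jy)$ and $\nu=2\pi(1+2^j\xi)$. The \emph{profile} and the \emph{energy} of $f$ are
\[
b(\eta)=\widehat{f^\circ}(2^j\xi+\eta),\qquad\cE_f=(f^\circ)^2+\nu^{-2}\big((f^\circ)'\big)^2 .
\]
All derivatives of $b$ are bounded. Since $(f^\circ)'=O(\nu)$ and $(f^\circ)''+\nu^2f^\circ=O(\nu)$, we also have $\cE_f'=O(1)$.

We call a pair of functions $(a_1,a_2)$ \emph{$\delta$-nondegenerate} at a point if, at that point, $|a_1|\ge\delta$ and the quotient $r=a_2/a_1$ satisfies
\begin{equation}\label{nondeg}
|\im r|\ge\delta\qquad\text{or}\qquad|\re r'|\ge|\im r'|+\delta .
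\end{equation}

\begin{lemma}\label{cross}
Given $\delta>0$ and a bounded set of windows, there is $c\in(0,1)$ with the following property. Let $v_1,v_2$ be packets at $(z,j)$, let $u_1,u_2$ be packets at $(z',k)$, and suppose that $(z,j)$ $c$-crosses $(z',k)$.
\begin{itemize}
\item[(a)] If the windows of $(u_1,u_2)$ and the profiles of $(v_1,v_2)$ are $\delta$-nondegenerate at $0$, then some $\langle u_p,v_q\rangle$ is not zero.
\item[(b)] If $2^j\xi\le c$, $\cE_{u_1}(0)\ge\delta$, and the matrix $\big(\int y^{p-1}v_q^\circ(y)\,dy\big)_{p,q=1,2}$ has determinant of modulus at least $\delta$, then some $\langle u_1,v_q\rangle$ is not zero.
\end{itemize}
\end{lemma}

\begin{proof}
Put $h=2^{j-k}$, $y_0=2^{-k}(x-x')$ and $\eta=2^j(\xi'-\xi)$. All three have modulus at most $c$, and
\begin{equation}\label{pairing}
h^{-1/2}\langle u_p,v_q\rangle=\int u_p^\circ(y_0+hy)\,v_q^\circ(y)\,dy .
\end{equation}
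Assume that the inner products in question vanish.

(a) Let $a_p$ be the windows and $b_q$ the profiles. For small $c$ the pairs are $\delta/2$-nondegenerate at $y_0$ and $\eta$, and we evaluate all functions at these points. Expanding $a_p(y_0+hy)$ in \eqref{pairing} gives, with $\zeta=e^{2\pi ix\xi'}$,
\begin{equation}\label{jet}
\re\Big[\zeta\Big(a_p\overline{b_q}+\frac h{2\pi i}\,a_p'\overline{b_q'}\Big)\Big]=O(h^2).
\end{equation}
Let $\gamma=\zeta a_1\overline{b_1}$, $r=a_2/a_1$ and $\varrho=b_2/b_1$. The case $(p,q)=(1,1)$ gives $\re\gamma=O(h)$, so $|\im\gamma|\gtrsim1$. The cases $(2,1)$ and $(1,2)$ then give $\im r=O(h)$ and $\im\varrho=O(h)$. Thus both quotients satisfy the second alternative in \eqref{nondeg}, and so $|\re(r'\overline{\varrho'})|\ge\delta^2/4$.

Subtracting bounded real multiples of $u_1$ from $u_2$ and of $v_1$ from $v_2$, we can arrange $r,\varrho=O(h)$ without changing $r'$ and $\varrho'$. Now $a_2\overline{b_2}=O(h^2)$ and $\zeta a_2'\overline{b_2'}=\gamma r'\overline{\varrho'}+O(h)$. So \eqref{jet} for $(2,2)$ gives $\im\gamma\cdot\re(r'\overline{\varrho'})=O(h)$. This is a contradiction for small $c$.

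(b) Let $\nu=2\pi(1+2^k\xi')$, so that $h\nu\le6\pi c$ and $(u_1^\circ)''=O(\nu^2)$. Expand $u_1^\circ$ to first order in \eqref{pairing} and invert the matrix of moments. This gives $|u_1^\circ(y_0)|+h|(u_1^\circ)'(y_0)|\lesssim h^2\nu^2$. Hence $\cE_{u_1}(y_0)\lesssim c^2$, whereas $\cE_{u_1}(y_0)\ge\delta-O(c)$.
\end{proof}

\begin{prop}\label{recover}
There is a $K$-filtration whose tiles form a tiling $\cT$ with the following properties.
\begin{itemize}
\item[(i)] Every $R_\lambda$ is at bounded distance from some tile.
\item[(ii)] If $B\in\cD_j$ and $\Delta(B)$ is large enough, then $B\subset U_j$ when $\sigma(B)=1$, and $B\cap U_{j+1}=\emptyset$ when $\sigma(B)=0$. In particular, $\Delta$ is bounded on $\cT$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1. (A point for each basis function)} We find an integer $n_0\ge1$, a number $\delta>0$, and points $z_\lambda^*\in\Omega$ in a fixed dilate of $R_\lambda$, such that there are
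\begin{itemize}
\item[$(-)$] packets $v_1,v_2\in\ran P_{j_\lambda+n_0}$ at $(z^*_\lambda,j_\lambda)$ whose profiles are $\delta$-nondegenerate at $0$;
\item[$(+)$] packets $u_1,u_2\in\ker P_{j_\lambda-n_0}$ at $(z^*_\lambda,j_\lambda)$ whose windows are $\delta$-nondegenerate at $0$, with $\cE_{u_1}(0)\ge\delta$.
\end{itemize}
Write $\varphi=\varphi_\lambda$ and $R=R_\lambda$, and assume by dilation that $j_\lambda=0$. On $[0,\infty)$ the function $\hat\varphi$ has squared norm $1/2$, has bounded derivative, and decays away from $\xi_R$. So $|\hat\varphi|\gtrsim1$ on an interval $J\subset(0,\infty)$ of length $\asymp1$, at distance $\lesssim1$ from $\xi_R$ and $\gtrsim1$ from $0$. Choose a real even function $m$, uniformly bounded together with each derivative, with $m(\xi)=\xi-\xi_R$ on $J$. Set
\[
v_1=\varphi,\qquad v_2=P_{n_0}\Op(m)\varphi .
\]
By Lemma \ref{basic}(d), $\|v_2-\Op(m)\varphi\|\lesssim2^{-n_0}$. So $r=\hat v_2/\hat v_1$ satisfies $\|r-m\|_{L^2(J)}\lesssim2^{-n_0}$. For a large fixed $n_0$ this forces $\re r'\ge1/2$ at some point of $J$, since otherwise $\re r-m$ would have slope below $-1/2$ throughout $J$. If $|\im r'|\le1/4$ at that point, the second alternative of \eqref{nondeg} holds there. If not, the first alternative holds at some point of $J$ with $\delta\gtrsim1$, because $r''$ is bounded on $J$. Call the resulting point $\xi^*$.

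Now regard $\varphi$ as a packet at $((x_R,\xi^*),0)$, with window $a_1$. We have $|\varphi^\circ|\gtrsim1$ at some point at distance $\lesssim1$ from $0$. Hence $|a_1|\gtrsim1$ and $\cE_\varphi\gtrsim1$ on an interval $J'$ of length $\asymp1$ around that point. Take a fixed real $\chi\in C_c^\infty$ with $\chi(y)=y$ on $J'$, and set
\[
u_1=\varphi,\qquad u_2=(1-P_{-n_0})\big(\chi(\cdot-x_R)\varphi\big).
\]
By Lemma \ref{basic}(d) and (a), $u_2$ has a window $a_2$ with $\|a_2-\chi a_1\|\lesssim2^{-n_0}$. The argument above gives a point $y^*\in J'$ at which $(a_1,a_2)$ is nondegenerate. Put $z_\lambda^*=(x_R+y^*,\xi^*)$. The quotient of the two profiles does not depend on the time centre, so $(-)$ and $(+)$ both hold.

\emph{Step 2. (Points far from the basis)} Let $z\in B\in\cD_j$, and let $g_0(y)=e^{-\pi y^2}$. If $f$ is a packet at $(z,j)$, then by Lemma \ref{labels} the packet $(P_j-\sigma(B))f$ has a window that tends to $0$ in $\cS$ as $\Delta(B)\to\infty$. We use this in three cases.

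Suppose $\sigma(B)=0$. Let $f_1,f_2$ have the windows $e^{-2\pi ix\xi}g_0$ and $ie^{-2\pi ix\xi}g_0$. Then $u_p=(1-P_j)f_p$ satisfy $(+)$ at $(z,j)$, with $\delta=1/2$, once $\Delta(B)$ is large.

Suppose $\sigma(B)=1$ and $2^j\xi\le1$. Take $f_1^\circ=g_0$ and $f_2^\circ=g_0'$. For large $\Delta(B)$, the packets $v_q=P_jf_q$ satisfy the determinant condition of Lemma \ref{cross}(b) with $\delta=1/2$. Let $c_0$ be the constant of that lemma for all the packets chosen so far.

Suppose $\sigma(B)=1$ and $2^j\xi>c_0$. Choose $g\in\cS$ with $\hat g(0)=1$ and $\hat g=0$ outside $[-c_0,c_0]$. The packets $f_1,f_2$ with windows $g$ and $ig$ have profiles with $|b_1(0)|=1/2$ and $b_2(0)=ib_1(0)$. So $v_q=P_jf_q$ satisfy $(-)$ at $(z,j)$, with $\delta=1/4$, once $\Delta(B)$ is large.

\emph{Step 3. (The filtration)} Choose $\Delta_0$ such that Step 2 applies when $\Delta(B)\ge\Delta_0$. Put all the pairs $(z_\lambda^*,j_\lambda)$ into both $\cM^-$ and $\cM^+$. If $z\in B\in\cD_j$ and $\Delta(B)\ge\Delta_0$, put $(z,j)$ into $\cM^-$ when $\sigma(B)=1$, and into $\cM^+$ when $\sigma(B)=0$.

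For $k-j\ge2n_0$ the spaces $\ran P_{j+n_0}$ and $\ker P_{k-n_0}$ are orthogonal. By Lemma \ref{cross}, no element of $\cM^-$ $c$-crosses an element of $\cM^+$ if $c\le\min\{c_0,2^{-2n_0}\}$ is small enough. Take the filtration and the integer $n$ from Lemma \ref{separate}. Then $z_\lambda^*\in U_{j_\lambda+n}\setminus U_{j_\lambda-n}$, which proves (i).

Let $z\in B\in\cD_j$, and let $B'$ be the dyadic box of level $j-n$ or $j+n+1$ that contains $z$. If $\Delta(B)$ is large, then $\Delta(B')\ge\Delta_0$. Moreover $\sigma(B')=\sigma(B)$, by Lemma \ref{labels}(b) applied to $f=w_{B'}$. So $(z,j-n)\in\cM^-$ if $\sigma(B)=1$, and $(z,j+n+1)\in\cM^+$ if $\sigma(B)=0$. This proves (ii).

\emph{Step 4. (The tiles cover $\Omega$)} By the definition of a filtration, $\Omega\setminus\bigcup U_j$ has the form $\R\times F$. Suppose $|F|>0$. By completeness there are a density point $\xi\in F$ and an index $\lambda$ with $\hat\varphi_\lambda(\xi)\ne0$. Let $B_j\in\cD_j$ contain $(0,\xi)$, and let $j\to+\infty$. No tile meets $\R\times F$, so the distance from $B_j$ to $\cT$ tends to infinity. By (i) we have $\Delta(B_j)\to\infty$, and by (ii) eventually $\sigma(B_j)=0$. Apply Lemma \ref{labels}(b) to the real and imaginary parts of $f_j=M_\xi D_{2^j}g_0$. This gives $2^{j/2}\|P_jf_j\|_\infty\to0$, and therefore
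\[
\hat\varphi_\lambda(\xi)=\lim2^{j/2}\langle\varphi_\lambda,f_j\rangle=\lim2^{j/2}\langle\varphi_\lambda,P_jf_j\rangle=0,
\]
a contradiction.

Likewise $\bigcap U_j=F'\times[0,\infty)$. If $|F'|>0$, choose a density point $x\in F'$ and an index $\lambda$ with $\varphi_\lambda(x)\ne0$. As $j\to-\infty$, the boxes $B_j\ni(x,0)$ satisfy $\Delta(B_j)\to\infty$ and eventually $\sigma(B_j)=1$. For $f_j=T_xD_{2^j}g_0$ we get $2^{-j/2}\|(1-P_j)f_j\|_1\to0$. Hence $\varphi_\lambda(x)=\lim2^{-j/2}\langle\varphi_\lambda,(1-P_j)f_j\rangle=0$, again a contradiction.
\end{proof}

\subsection{Characterization of wave packet bases}
It remains to match the basis functions with the tiles one by one.

\begin{tm}\label{main}
For a family of boxes $\{R_\lambda\}_{\lambda\in\Lambda}$ the following are equivalent.
\begin{itemize}
\item[(a)] There is an orthonormal basis of $L^2(\R)$ adapted to $\{R_\lambda\}$.
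\item[(b)] There is a Riesz basis of $L^2(\R)$ such that both it and its dual basis are adapted to $\{R_\lambda\}$.
\item[(c)] The family $\{R_\lambda\}$ is equivalent to a regular tiling.
\end{itemize}
The tiling in \emph{(c)} can be chosen to consist of dyadic boxes.
\end{tm}

\begin{proof}
Theorem \ref{existence} shows that (c) implies (a), and (a) trivially implies (b).

Assume (b), with basis $\varphi_\lambda$, dual basis $\tilde\varphi_\lambda$, and $R_\lambda\in\cD_{j_\lambda}$. As before, each box occurs boundedly often. The idempotents $E_j=\sum_{j_\lambda<j}\langle\cdot,\tilde\varphi_\lambda\rangle\varphi_\lambda$ are uniformly bounded, and the proof of Lemma \ref{labels}(a) shows that $E_j=O_j(1)$. The projections $P_j=E_j(1+E_j-E_j^*)^{-1}$ onto their ranges are then increasing and $O_j(1)$. With $Q_j=P_{j+1}-P_j$, the packets $Q_j\varphi_\lambda$, $j_\lambda=j$, form a Riesz basis of $\ran Q_j$ with uniform bounds. Let $S_j=O_j(1)$ be its frame operator. The functions $(S_j+1-Q_j)^{-1/2}Q_j\varphi_\lambda$ form an adapted orthonormal basis. So (b) implies (a).

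Now assume (a), and keep the notation of the preceding subsections. Let $\cT$ be the tiling of Proposition \ref{recover}. Let $\{\psi_B\}_{B\in\cT}$ be the basis of Proposition \ref{construct}, with scale projections $P_j'$. Since $\|P_j'-\Pi_j\|\le1/4$, the function $\sigma$ of this second basis equals $1$ at $B\in\cD_j$ exactly when $B\subset U_j$. Property (ii) and Lemma \ref{labels}(b), applied to both bases, give
\begin{equation}\label{agree}
\|(P_j-P_j')w_B\|\to0\qquad\text{as }\Delta(B)\to\infty,\quad B\in\cD_j .
\end{equation}

\emph{Step 1. (Comparison with auxiliary boxes)} Let $\cK=\bigoplus_{j\in\Z}L^2(\R)$. We identify it with $\ell^2(\cD)$ by using the basis of level $j$ in the $j$-th summand. Define $S:\cK\oplus\ell^2(\Lambda)\to\cK$ by
\[
S(f,c)_j=P_jf_j+\sum_{j_\lambda=j}c_\lambda\varphi_\lambda+(1-P_{j+1})f_{j+1}.
\]
This operator is unitary, because $P_j+Q_j+(1-P_{j+1})=1$. Define $S'$ in the same way from the second basis. Then $V=S'^*S$ is a unitary matrix from $\ell^2(\cD\sqcup\Lambda)$ to $\ell^2(\cD\sqcup\cT)$.

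Its entries vanish unless the levels of the two boxes differ by at most one. The remaining entries decay rapidly, since they are sums of at most two inner products of wave packets. By Schur's test there is $r$ such that deleting all entries between boxes at distance greater than $r$ changes $V$ by at most $1/4$ in norm. Each row and column then has boundedly many non-zero entries.

By \eqref{agree}, the row and the column of $V$ with index $B\in\cD$ approach those of the identity as $\Delta(B)\to\infty$. For large $\Delta_1$ we can therefore replace all rows and columns with $\Delta(B)>\Delta_1$ by those of the identity, at a further cost of at most $1/4$. The resulting matrix is still invertible. With $\cY=\{B\in\cD:\Delta(B)\le\Delta_1\}$, its remaining block is an invertible matrix
\begin{equation}\label{stable}
\ell^2(\cY\sqcup\Lambda)\longrightarrow\ell^2(\cY\sqcup\cT)
\end{equation}
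that connects only boxes at distance at most $r$.

\emph{Step 2. (Removal of the auxiliary boxes)} The following count is in the spirit of Whyte \cite{Wh}. Enlarge $r$ so that every box of $\cY$ is within $r$ of some $R_\lambda$ and of some tile. Let the integer $M$ bound the number of dyadic boxes in a ball of radius $r$, and put $L=M+5$.

Let $F\subset\Lambda$ be finite. Denote by $p_k$, $t_k$, $y_k$ the numbers of elements of $\Lambda$, $\cT$, $\cY$ whose boxes are within distance $kr$ of $\{R_\lambda:\lambda\in F\}$. Put $d_k=y_{k+1}-y_k$. Since \eqref{stable} is injective, $p_k+y_k\le t_{k+1}+y_{k+1}$, that is,
\[
p_k-t_{k+1}\le d_k .
\]
Assigning to each box of $\cY$ a nearby element of $\Lambda$, or a nearby tile, we also find
\[
\sum_{1\le l\le k-2}d_l\le M(p_k-p_0),\qquad\sum_{k+2\le l\le L-2}d_l\le M(t_L-t_{k+1}).
\]
Choose $k\in\{1,\dots,L-2\}$ for which $d_k$ is smallest. The two sums together have at least $M$ terms, so
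\[
(p_k-p_0)+(t_L-t_{k+1})\ge d_k\ge p_k-t_{k+1}.
\]
Thus $t_L\ge p_0\ge\#F$. The adjoint of \eqref{stable} gives the same inequality with $\Lambda$ and $\cT$ interchanged. By Hall's theorem there is a bijection $\Lambda\to\cT$ that moves the boxes by at most $Lr$. This proves (c).
\end{proof}

\begin{rems}
1. Tiling alone is not sufficient. If $U_{j+1}=U_j$ in a filtration, then $U_j$ is empty or equal to $\Omega$. So the levels of the tiles form an interval of integers, and the numbers $\log s_{R_\lambda}$ of any basis have bounded gaps. For example, if the strip $k-1\le\xi<k$ is tiled by boxes of length $k!$ for each $k\ge1$, the resulting tiling carries no adapted orthonormal basis.

2. Section 3 extends to $\R^d$. Boxes are then products of $d$ boxes of equal length, and packets are defined by the condition in Lemma \ref{basic}(a) for tensor products of local cosines, so that they have $2^d$ frequency peaks. One takes the symbols $a_j$ even in each frequency variable and replaces $W(t)$ by its $d$-th tensor power. The proof of Lemma \ref{labels}(b) is one-dimensional, and we make no claim about the converse for $d>1$.

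3. Theorem \ref{main} concerns $L^2(\R)$ and boxes parallel to the axes. For the $\alpha$-tilings, the associated Banach spaces are described by the frames of \cite{Fo} and the brushlet bases of \cite{BN1}. The coefficient spaces of a general regular tiling, and tilings by chirped boxes, are not studied here.
\end{rems}

\end{document}
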